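\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
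\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title{Kostka--Foulkes polynomials for real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the local intersection cohomology of the orbit closures in the space $\{x\in G((z)) : x(-z)^{\tp}=x(z)\}$ of Hermitian elements of a loop group. The simple perverse sheaves are indexed by the $K$-types of the equal rank real forms of the dual group. Their stalks are graded multiplicities of $K$-types in tempered representations. For $G=GL_N$ these stalks include the cohomology of symplectic Springer fibers, and self-evacuating tabloids count $K$-types of representations of unitary groups.
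\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Kostka--Foulkes polynomials have three descriptions. They expand irreducible characters in Hall--Littlewood polynomials. They are graded versions of weight multiplicities, or equivalently of the multiplicities of $K$-types in principal series of a complex group. And by Lusztig's theorem \cite{Lusztig}, the starting point of the geometric Satake equivalence, they record the intersection cohomology of Schubert varieties in the affine Grassmannian. In type A they also describe the cohomology of Springer fibers. We recall what we need of this story in Section~\ref{sec:background}.

There are signs that the story has a folded version. Chmutov, Frieden, Kim, Lewis and Yudovina \cite{CFKLY} defined an evacuation map on tabloids, and counted its fixed points by evaluating Kostka--Foulkes and Green polynomials at $-1$. By a theorem of Kim \cite{Kim}, the same evaluations describe Springer fibers of types B, C and D, once the grading is forgotten. The nilpotent cones of these types occur as fixed loci of an involution of the loop group of $GL_N$, namely $x(z)\mapsto x(-z)^{\tp}$. This involution makes sense in every type, and we ask what replaces Lusztig's theorem on its fixed locus $X$.

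The answer comes from real groups. Vogan proved that the irreducible representations of a maximal compact subgroup $K$ (the \emph{$K$-types}) are in bijection with the irreducible tempered representations of real infinitesimal character. The matrix of multiplicities between these two sets controls the restriction to $K$ of every standard representation. In Section~\ref{sec:polynomials} we deform this matrix to a matrix of polynomials. Our main result (Theorem~\ref{main}) says that these polynomials are the stalks of the simple perverse sheaves on $X$, and that convolution with Satake sheaves is the tensor product of representations of $K$. Thus Vogan's branching matrix is a Kazhdan--Lusztig matrix for the dual loop group. The theorem covers every real semisimple Lie algebra of equal rank, including the exceptional ones, and every equivariant local system. Along generic orbits it is a graded form of Blattner's formula.

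Several earlier works are close to ours. Lusztig and Yun \cite{LY} studied twisted involutions in affine Weyl groups, which model Hermitian forms for an \emph{unramified} extension, and found the usual polynomials with $q$ replaced by $-q$. Our extension is ramified. The fixed loci in affine Grassmannian slices were introduced by Lu, Wang and Weekes \cite{LWW}; see also \cite{Li} for type A. Chen and Yi \cite{CY} studied orbit closures in untwisted loop spaces of symmetric varieties. An affine form of Vogan duality, relating real forms of loop groups to coherent sheaves on the dual side, was proposed by Ben-Zvi and Nadler \cite{BZN}, and our theorem is in the spirit of that proposal. To our knowledge the stalks on $X$ had not been computed in general type, nor identified with multiplicities of $K$-types.

The proof occupies Section~\ref{sec:proof}. We construct a Satake transform for $X$, prove a Plancherel formula for it, and show that it respects Verdier duality. The reduction to rank one follows Hironaka's method for spherical functions on Hermitian forms \cite{Hironaka}. The use of asymptotics follows Sakellaridis and Venkatesh \cite{SV}, and the factorization of point counts over a curve is modelled on \cite{BFGM,SW}. Section~\ref{sec:open} lists some questions, and the Appendix contains the foundations for sheaves on $X$.

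\section{Background}\label{sec:background}

\subsection{Conventions}

Let $G$ be a split connected reductive group whose center is connected and whose derived group is simply connected, for instance $GL_N$. Every root system occurs. Both hypotheses pass to Levi subgroups and to the complex dual group $\check G$. Fix a pinning, with Borel subgroup $TN$ and Weyl group $W$. Let $g\mapsto g^{\tp}$ be the anti-involution that fixes $T$ pointwise and exchanges the pinned simple root subgroups with their opposites.

Let $\La=X_*(T)$, which is the weight lattice of $\check G$, and let $R\supset R^+$ be the roots and positive roots of $\check G$. Write $\rho$ and $\check\rho$ for the half-sums of the positive roots and coroots of $\check G$, put $\hgt\nu=\langle\nu,\check\rho\rangle$, and let $\le$ be the dominance order. Fix a $W$-invariant Euclidean inner product $(\ ,\ )$ on $\La\otimes\mathbb R$. The coefficient of $e^\nu$ in $\phi$ is denoted $[e^\nu]\phi$.

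\subsection{Real groups}

\subsubsection{Types}
Put $s_0=\exp(\pi i\check\rho)\in\check T$ and $\cI=\{s\in\check T: s^2=s_0^2\}$. Each $s\in\cI$ defines a real form of $\check G$, with Cartan involution $\Ad(s)$ and complexified maximal compact subgroup $K_s=Z_{\check G}(s)$. The group $K_s$ is connected, and its Weyl group $W_s$ is the stabilizer of $s$ in $W$. The $W$-orbits in $\cI$ index the pure inner forms of the quasi-split form given by $s_0$. Since $\check G$ has connected center, every inner involution of $\check G$ is conjugate to some $\Ad(s)$.

A root $\alpha$ is \emph{compact} for $s$ if $\alpha(s)=1$, and \emph{noncompact} otherwise. Write $R=R_c\sqcup R_n$ and $\rho=\rho_c+\rho_n$ accordingly; these depend on $s$. Set
\[
\Delta_s=e^{\rho_c}\prod_{\alpha\in R_c^+}(1-e^{-\alpha}),\qquad
\Gamma_s=e^{\rho_n}\prod_{\alpha\in R_n^+}(1-te^{-\alpha}).
\]

All representations of $K_s$ and of the real form are taken to have weights in $\rho+\La$. This is a harmless twist, since $\rho+\La$ contains a $W$-invariant element $\zeta$, and tensoring with $\zeta$ gives ordinary representations. A \emph{type} is a pair $(s,\tau)$, up to $W$-conjugacy, with $\tau$ an irreducible representation of $K_s$. We usually omit $s$, and we write $\kappa_\tau$ for the highest weight of $\tau$ plus $\rho_c$. The characters $\chi_\tau$ of the types form a basis of
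\[
\cK=\{(\phi_s)_{s\in\cI} : \phi_s\in\ZZ[\rho+\La],\ \phi_{ws}=w\phi_s\text{ for all }w\in W\},
\]
which is a module over the representation ring $\ZZ[\La]^W$ of $\check G$.

\subsubsection{Vogan's theorem}
Consider the zonotope $\cZ_s=\sum_{\alpha\in R_n^+}[-\alpha/2,\alpha/2]$. Its support function is $\|\xi\|_s=\frac12\sum_{\alpha\in R_n^+}|(\alpha,\xi)|$. Let $\xi_\tau$ be the vector to $\kappa_\tau$ from the nearest point of $\cZ_s$. Equivalently, $\xi_\tau$ is the unique maximizer of
\begin{equation}\label{eq:F}
F(\xi)=(\kappa_\tau,\xi)-\|\xi\|_s-\tfrac12|\xi|^2,
\end{equation}
and the maximum is $\frac12|\xi_\tau|^2$. Let $\cK_{\le r}$ and $\cK_{<r}$ be the spans of the $\chi_\tau$ with $|\xi_\tau|\le r$ and $|\xi_\tau|<r$. They have finite rank. (Zonotopes are used in the same way in \cite{SVdB}.)

The vector $\xi_\tau$ is the one that Vogan attaches to $\tau$. Indeed, choose a Weyl chamber $C$ containing $\kappa_\tau+\rho_c$, with half-sum of positive roots $\rho_C$. Vogan's vector is the projection of $\kappa_\tau+\rho_c-\rho_C$ to $C$; see \cite[\S\S1--2]{SRV}. Now $\xi_\tau$ is $K_s$-dominant because $\kappa_\tau$ is strictly so, and on $K_s$-dominant vectors we have
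\[
F(\xi)=(\kappa_\tau+\rho_c,\xi)-\tfrac12\sum_{\alpha\in R^+}|(\alpha,\xi)|-\tfrac12|\xi|^2 .
\]
The last two terms are $W$-invariant, so the maximizer lies in $C$. On $C$ it is the stated projection.

\begin{theorem}[Vogan {\cite[Ch.~6]{VoganBook}, \cite{VoganBranching}}]\label{vogan}
There is a bijection $\tau\mapsto\pi_\tau$ from the irreducible representations of $K_s$ to the irreducible tempered representations of the real form that have real infinitesimal character. The infinitesimal character of $\pi_\tau$ is $\xi_\tau$. The type $\tau$ occurs once in $\pi_\tau$, and every other type $\tau'$ in $\pi_\tau$ satisfies $|\xi_{\tau'}|>|\xi_\tau|$.
\end{theorem}

\subsection{Hermitian elements of the loop group}

We work over $\overline{\FF}_p$ with $p$ large in terms of $G$, and use $\ell$-adic sheaves, identifying $\overline{\mathbb Q}_\ell$ with $\CC$. Let $E$ be the field of Laurent series in $z$, let $\cO$ be its ring of integers, and put $J=G(\cO)$. We write $\bar g(z)=g(-z)$ and $g^*=\bar g^{\tp}$. The group $G(E)$ acts on
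\[
X=\{x\in G(E):x^*=x\}
\]
by $g\cdot x=gxg^*$. For dominant $\la\in\La$, put $X_\la=X\cap Jz^\la J$ and $X_{\le\la}=X\cap\overline{Jz^\la J}$. A subscript $1$ on a group, as in $N_1$, denotes its points over power series in $z^{-1}$ that are trivial at $z=\infty$. The next result is proved in the Appendix.

\begin{proposition}\label{geometry}
Let $\la$ be dominant, with centralizer $L\subset G$.
\begin{enumerate}
\item Each $J$-orbit $\OO$ in $X_\la$ is open and closed in $X_\la$, and contains a point $z^\la y$ with $y\in L$ and $y^{\tp}=\la(-1)y$. The element $y$ is unique up to $y\mapsto lyl^{\tp}$ with $l\in L$. The stabilizer of $z^\la y$ is an extension of $H=\{l\in L:lyl^{\tp}=y\}$ by a pro-unipotent group.
\item The quotient $J\backslash X$ has finite-dimensional smooth charts, in which the dimension of $\OO$ is, up to an additive constant,
\[
d(\OO)=\hgt\la+\tfrac14(\dim L-\dim T)-\tfrac12\dim H .
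\]
Intersection complexes and Verdier duality are defined in these charts. Convolution with the Satake sheaf $\IC_V$ of a representation $V$ of $\check G$ commutes with duality and preserves purity.
\item The set of Laurent polynomial loops $x=x^*$ that lie in $N_1z^\la T_1N_1^-y$ is a transversal slice $\cS$ to $\OO$ at $z^\la y$, and an action of $\mathbb G_m$ contracts it to that point. The intersection complexes are pointwise pure.
\item Over a finite field $\FF_q$, there is a $G(E)$-invariant measure on $X$ for which the $J$-orbit of a rational point $z^\la y$ has volume $q^{d(\OO)+\dim H}/|H(\FF_q)|$.
\end{enumerate}
\end{proposition}

A \emph{parameter} is a pair $a=(\OO_a,\cL_a)$ consisting of an orbit and an irreducible equivariant local system on it. The local system is a character of the elementary abelian $2$-group $\pi_0(H)$. We write $\la_a$ and $d_a$ for the invariants of $\OO_a$, and $\IC_a$ for the intersection complex that restricts to $\cL_a[d_a]$ on $\OO_a$.

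If $\la$ is regular, then $X_\la$ is empty unless $\la=2\nu$ with $\nu\in\La$. In that case it is a single orbit, $d=2\hgt\nu$, and $H=T[2]$. For $s\in\cI$, the element $s/s_0\in\Hom(\La,\pm1)$ is a character $\eta_s$ of $\La/2\La=T[2]$. So the \emph{regular} parameters are the pairs $(\nu,s)$, with $\nu$ regular dominant and $s\in\cI$.

\begin{lemma}\label{count}
For every $r$, the number of parameters with $|\la_a|\le2r$ is the rank of $\cK_{\le r}$.
\end{lemma}

\begin{proof}
We use the local Langlands correspondence for real groups, in the form of \cite{ABV,VoganLLC}. It matches the irreducible tempered representations of all the pure inner forms with the pairs consisting of a tempered Langlands parameter $\varphi$ and a character of the component group of its centralizer.

In our case the $L$-group is generated by $G(\CC)$ and an element $c$ that acts by $g\mapsto(g^{\tp})^{-1}$ and satisfies $c^2=(2\rho)(-1)=(2\zeta)(-1)$. A tempered parameter with real infinitesimal character $\la/2+\zeta$ is given on $W_{\mathbb R}=\CC^\times\cup\CC^\times j$ by $\varphi(w)=(w/|w|)^{\la+2\zeta}$ and $\varphi(j)=yc$. The relations of $W_{\mathbb R}$ say exactly that $y\in L$ and $y^{\tp}=\la(-1)y$. Conjugation by $l\in L$ sends $y$ to $lyl^{\tp}$, and the centralizer of $\varphi$ is $H$. As $p$ is large, these classes and component groups are the same over $\CC$ and over $\overline{\FF}_p$. Now apply Proposition~\ref{geometry}(1) and Theorem~\ref{vogan}.
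\end{proof}

\section{The polynomials and the main result}\label{sec:polynomials}

In this section we attach a Hall--Littlewood polynomial to each type, and use these to define Kostka--Foulkes polynomials. We then state the main theorem and apply it to tabloids.

\subsection{Hall--Littlewood polynomials for real groups}

\begin{definition}
For a type $(s,\tau)$, let $P_\tau\in\cK[t]$ be the family supported on the $W$-orbit of $s$ whose $s$-component is
\[
\frac1{\Delta_s}\sum_{w\in W_s}\sgn(w)\,w\Bigl(e^{\kappa_\tau}\prod_{\alpha\in R_n,\ (\alpha,\xi_\tau)>0}(1-te^{-\alpha})\Bigr).
\]
Define polynomials $m_{\tau\sigma}(t)$ by $\chi_\tau=\sum_\sigma m_{\tau\sigma}(t)P_\sigma$.
\end{definition}

The definition makes sense by part (1) of the next proposition. For $0\le t<1$, define a symmetric bilinear form on $\cK_\CC$ by
\begin{equation}\label{eq:form}
[\phi,\psi]=\frac1{|W|}\sum_{s\in\cI}\,[e^0]\ \frac{\phi_s\,\psi_s^\vee\,\Delta_s\Delta_s^\vee}{\Gamma_s\Gamma_s^\vee},
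\end{equation}
where $(e^\nu)^\vee=e^{-\nu}$ and the denominator is expanded in powers of $t$. This is an integral over a compact torus. It is positive definite on real elements, and at $t=0$ the $\chi_\tau$ are orthonormal.

\begin{proposition}\label{HL}
Let $\tau$ and $\sigma$ be types, and put $r=|\xi_\tau|$.
\begin{enumerate}
\item We have $P_\tau\in\chi_\tau+\cK_{<r}[t]$.
\item The element $P_\tau$ is orthogonal to $\cK_{<r}$.
\item The value $m_{\tau\sigma}(1)$ is the multiplicity of $\tau$ in $\pi_\sigma$. It is zero if the two types belong to different $W$-orbits in $\cI$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\kappa=\kappa_\tau$ and $\xi=\xi_\tau$. Let $\mathfrak l+\fu$ be the parabolic subalgebra of $\check\g$ defined by $\xi$, with $\fu=\fu_c+\fu_n$. The point $\kappa-\xi$ lies on the face of $\cZ_s$ that maximizes $(\,\cdot\,,\xi)$. So it is a combination of the positive noncompact roots, for a chamber containing $\xi$, with coefficients in $[-\frac12,\frac12]$, in which every root of $\fu_n$ has coefficient $\frac12$.

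Subtracting a nonempty sum of distinct roots of $\fu_n$ from $\kappa-\xi$ gives a point of $\cZ_s$ off that face. Subtracting the same sum from $\kappa$ therefore gives a point at distance less than $r$ from $\cZ_s$. This proves (1).

For a type $\tau'$ of $K_s$ we have
\[
[P_\tau,\chi_{\tau'}]=\sum_{w\in W_s}\sgn(w)\,[e^{w\kappa_{\tau'}}]\ e^\kappa\prod_{\alpha\in R_n,\ (\alpha,\xi)\ge0}(1-te^\alpha)^{-1}.
\]
Every exponent $\kappa'$ of the series satisfies $(\kappa',\xi)\ge\|\xi\|_s+|\xi|^2$, so it has distance at least $r$ from $\cZ_s$. This proves (2).

For (3), it suffices to show that the multiplicity pairing of $P_\tau|_{t=1}$ with $\pi_\sigma$ is $\delta_{\tau\sigma}$. If $r\le|\xi_\sigma|$, this follows from (1) and Theorem~\ref{vogan}. In general, Kostant's theorem and the Hochschild--Serre spectral sequence \cite[\S5.2]{VoganBook} identify the pairing, up to sign, with
\[
\sum_i(-1)^i\,[H^i(\fu,\pi_\sigma):V'].
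\]
Here $V'$ is the irreducible $(\mathfrak l\cap\mathfrak k)$-module with infinitesimal character $\kappa-2\rho(\fu_n)-\rho(\fu_c)$. The central element $\xi$ of $\mathfrak l$ acts on $V'$ by $|\xi|^2-(\rho(\fu),\xi)$. By the Casselman--Osborne theorem \cite[\S3.1]{VoganBook}, its eigenvalues on $H^i(\fu,\pi_\sigma)$ have the form $(w\xi_\sigma-\rho(\fu),\xi)$ with $w\in W$. So the pairing vanishes when $r>|\xi_\sigma|$.
\end{proof}

For a regular parameter $(\nu,s)$, let $\tau(\nu,s)$ be the type of $K_s$ with $\kappa=\nu+\rho_n$. Its vector $\xi$ is $\nu$, and it is the lowest $K$-type of the discrete series representation with Harish-Chandra parameter $\nu$.

\subsection{Statement of the main result}

\begin{theorem}\label{main}
The map $(\nu,s)\mapsto\tau(\nu,s)$ extends to a bijection $a\mapsto\tau(a)$ from parameters to types, such that $\xi_{\tau(a)}$ is $W$-conjugate to $\la_a/2$ and the following hold.
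\begin{enumerate}
\item The restriction of $\mathcal H^i(\IC_a)$ to $\OO_b$ vanishes unless $i\equiv d_b\pmod 2$, and
\[
\sum_{j}\bigl[\mathcal H^{-d_b-2j}(\IC_a)|_{\OO_b}:\cL_b\bigr]\,t^j=m_{\tau(a)\tau(b)}(t).
\]
In particular, the total multiplicity of $\cL_b$ in the stalks of $\IC_a$ equals the multiplicity of the $K$-type $\tau(a)$ in the tempered representation $\pi_{\tau(b)}$.
\item For every representation $V$ of $\check G$, the convolution $\IC_V*\IC_a$ is perverse and semisimple. It contains $\IC_b$ as many times as $V\otimes\tau(a)$ contains $\tau(b)$.
\item If $b=(\nu,s)$ is regular and $\tau$ is a type of $K_s$, then
\[
m_{\tau\,\tau(b)}(t)=\sum_{w\in W_s}\sgn(w)\,[e^{w\kappa_\tau-\nu-\rho_n}]\prod_{\alpha\in R_n^+}\frac1{1-te^\alpha}.
\]
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:proof}. One consequence is that every $m_{\tau\sigma}(t)$ has nonnegative coefficients. Another is that $\IC_a$ and $\IC_b$ lie in different blocks for the stalk matrix when their types belong to different real forms.

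\begin{example}
Let $G=GL_2$ and $s=s_0$, so that the real form is $U(1,1)$. The orbit with $\la=(1,1)$ has $d=-1$, and its type is $e^{(1/2,1/2)}$. The orbit with $\la=(2,0)$ has $d=1$, and the type of its trivial local system is $\tau=e^{(3/2,-1/2)}$. We have
\[
\chi_\tau=P_\tau+t\,e^{(1/2,1/2)}.
\]
The slice is the nilpotent cone of $\mathfrak{sp}_2$, and the formula says that this cone is rationally smooth. The two nontrivial local systems on its regular orbit that come from the compact forms $U(2,0)$ and $U(0,2)$ have $P_\tau=\chi_\tau$. Both restrict to the cuspidal local system, which is therefore clean.
\end{example}

Now let $G=GL_N$, so that the real forms are the unitary groups $U(k,N-k)$. Let $\tau_0$ be the type of the trivial local system on the orbit $X_0$, and let $K$ be the corresponding group $K_s$.

\begin{corollary}
Let $\mu$ be a partition of $2n$ with at most $N$ parts, in which each odd part has even multiplicity. The number of self-evacuating tabloids of shape $\mu$ is
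\[
\sum_b\dim\Hom_K\bigl((\CC^N)^{\otimes n}\otimes\tau_0,\ \pi_{\tau(b)}\bigr),
\]
summed over the parameters with $\la_b=\mu$ whose type belongs to the same real form as $\tau_0$.
\end{corollary}

\begin{proof}
The set $X_\mu$ is a single orbit. A point of it is a lattice $M$ with a Hermitian form, such that $M\subset M^\vee$. The residue of the form makes $M^\vee/M$ a symplectic space of dimension $2n$, on which $z$ acts as a nilpotent element $e\in\mathfrak{sp}_{2n}$ of Jordan type $\mu$.

Convolve the constant sheaf on $X_0$ with $n$ copies of $\IC_{\CC^N}$. Up to shift, the stalk at $M$ is the cohomology of the variety of chains of lattices $M\subset M_1\subset\dots\subset M_n=M_n^\vee$ with one-dimensional steps. This variety is the Springer fiber of $e$. By Theorem~\ref{main}(1) and (2), the dimension of the stalk is the displayed sum. By \cite[Main Theorem~2]{Kim} it is also the Green polynomial value $\mathcal Q^\mu_{(2^n)}(-1)$, which counts self-evacuating tabloids by \cite[Thm.~4.2]{CFKLY}.
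\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We pass from sheaves to functions and construct a transform $S$ from functions on $J\backslash X$ to $\cK$. We show that $S$ is an isometry and respects duality. These two facts force it to send intersection complexes to irreducible characters.

\subsection{Functions}

Fix an even power $q_0$ of $p$ such that every orbit has a base point $z^\la y$ over $\FF_{q_0}$ for which Frobenius acts trivially on $\pi_0(H)$. Only finitely many pairs $(L,y)$ are involved, so this is possible. We work over all the fields $k=\FF_q$ with $q=q_0^m$. From now on $E$, $J$ and $X$ refer to $k$-points. Note that $-1$ is a square in $k$.

Let $\bA$ be the ring of sequences $m\mapsto\sum_ic_i\gamma_i^m$ with $c_i\in\ZZ$ and $\gamma_i\in\CC^\times$. It has an involution $\iota$ that inverts each $\gamma_i$. Put $v=-q^{-1/2}\in\bA$ and $t=v^2=q^{-1}$.

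Let $Y_a$ be $v^{d_a}$ times the trace function of $\cL_a$, extended by zero. Let $\cM$ be the free $\bA$-module on the $Y_a$, and let $\cM_{\le r}$ be the span of those with $|\la_a|\le2r$. For each $q$, the $Y_a$ form a basis of the space $\cM_q$ of compactly supported $J$-invariant functions on $X$. Verdier duality gives an $\iota$-linear involution $\DD$ of $\cM$, which preserves each $\cM_{\le r}$. The trace function $I_a$ of $\IC_a$, normalized to have weight zero, satisfies
\begin{equation}\label{eq:IC}
\DD I_a=I_a,\qquad I_a=Y_a+\sum_{\la_b<\la_a}p_{ab}Y_b,\qquad p_{ab}\to0\text{ as }q\to\infty .
\end{equation}

Let $T_V$ be convolution with the trace function of the weight zero sheaf $\IC_V$. It commutes with $\DD$, and its Satake transform is the character $\chi_V$ \cite{Kato,Lusztig}. We call a map \emph{Hecke-linear} if it intertwines $T_V$ with multiplication by $\chi_V$ for all $V$.

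Put $\langle f,g\rangle=\int_Xfg$. The adjoint of $T_V$ is $T_{V^*}$. By Proposition~\ref{geometry}(4) and Lang's theorem, $\langle Y_a,Y_b\rangle\to\delta_{ab}$ as $q\to\infty$. Regard $\eta_s$ as a character of $T(k)$ modulo squares. For a regular parameter $(\nu,s)$, we have
\begin{equation}\label{eq:coef}
f(\nu,s):=v^{-2\hgt\nu}\avg_{u\in T(k)}\eta_s(u)f(z^{2\nu}u)=\langle f,Y_{(\nu,s)}\rangle,
\end{equation}
and this is the coefficient of $Y_{(\nu,s)}$ in $f$.

\subsection{The Satake transform}

Normalize Haar measure so that $N(\cO)$ has volume $1$. Define
\[
\cR_sf=\sum_{\nu\in\La}e^\nu\,v^{-2\hgt\nu}\avg_{u\in T(k)}\eta_s(u)\int_{N(E)}f(n\cdot z^{2\nu}u)\,dn .
\]

\begin{lemma}\label{support}
Suppose that $n\cdot z^{2\nu}u\in X_\la$. Then $2\nu\le\la$, and $n$ lies in a bounded set depending only on $\la-2\nu$. If $\la-2\nu$ is in the coroot lattice of the Levi factor of a standard parabolic subgroup $UL$, then $n\in U(\cO)L(E)$.
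\end{lemma}

\begin{proof}
Let $\omega$ be a dominant character of $T$. Take a representation of $G$ with lowest weight $-\omega$ and lowest weight vector $v_0$. Then $x=n\cdot z^{2\nu}u$ sends $v_0$ to $\omega(z^{2\nu}u)^{-1}nv_0$. Since $x\in Jz^\la J$, the vector $nv_0$ has a pole of order at most $\langle\omega,\la-2\nu\rangle$. The coefficient of $v_0$ in $nv_0$ is $1$, which gives the first claim. The vectors $nv_0$ embed $N$ as a closed subvariety, which gives the second. For the third, let $\omega$ run over the dominant characters of $L$.
\end{proof}

So the integrals converge, and $\cR_sf$ is supported in finitely many translates of the negative cone. All series below are expanded in that cone. The coefficients of $\cR_sf$ lie in $\bA$ when $f\in\cM$. Indeed, by the trace formula the average over $u$ is the trace of Frobenius on an isotypic part, for $T[2]$, of the cohomology of a bounded piece of $N(\cO)\backslash N(E)$. The Iwasawa decomposition shows, exactly as for the usual Satake transform, that $\cR_s$ is Hecke-linear. Put
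\begin{equation}\label{eq:defS}
A_sf=\cR_sf\prod_{\alpha\in R^+}\frac{1-e^{-\alpha}}{1-te^{-\alpha}},\qquad S_sf=\frac{\Gamma_s}{\Delta_s}\,A_sf .
\end{equation}

\begin{proposition}\label{symmetry}
Each $S_sf$ is a Laurent polynomial, and $S_{ws}f=wS_sf$ for all $w\in W$. Thus $S=(S_s)$ is a Hecke-linear map $\cM\to\cK\otimes\bA$.
\end{proposition}

\begin{proof}
First let $G=GL_2$, with positive root $\alpha$, and put $y=e^{-\alpha}$. Let $\eta$ be the quadratic character of $k^\times$, and write $\eta_s(u)=\eta_1(u_1)\eta_2(u_2)$. If $\eta_1\ne\eta_2$, then $\alpha$ is compact, $s$ is fixed by $W$, and $S_sf=e^{-\alpha/2}\cR_sf/(1-ty)$. If $\eta_1=\eta_2$, then $\alpha$ is noncompact and $S_sf=e^{\alpha/2}(1-y)\cR_sf$. In that case the conjugate $s'$ of $s$ has $\eta_{s'}(u)=\eta_s(u)\eta(u_1u_2)$.

Write $z^{2\nu}u=\operatorname{diag}(h_1,h_2)$, and let $\beta$ be the upper entry of $n$. Then
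\[
n\cdot z^{2\nu}u=\begin{pmatrix}h_1+h_2\beta\bar\beta&h_2\beta\\ h_2\bar\beta&h_2\end{pmatrix}.
\]
The norm $\beta\mapsto\beta\bar\beta$ maps $\cO^\times$ uniformly onto the units of $k[[z^2]]$ with square constant term. Using this, we compute the transform of each basis function.

\emph{Case 1: $f=Y_{(l,s)}$ is regular.} Put $m=l_1-l_2>0$. Only the weights $\nu=l-j\alpha$ with $j\ge0$ occur, and the powers of $v$ combine to $t^j$. Let $c$ be the leading coefficient of a diagonal entry of valuation $2l_2$. The matrix is then equivalent to $z^{2l}\operatorname{diag}(u_1u_2/c,\,c)$. The values of $\beta$ that contribute are as follows.
\begin{itemize}
\item For $j=0$, they have $\val\beta\ge0$. The volume is $1$, and $c=u_2$ up to squares.
\item For $0<j<m$, they have $\val\beta=-j$. The volume is $q^j(1-t)$, and $c=u_2$ up to squares.
\item For $j=m$, they have $\beta\in\beta_0z^{-m}+z^{1-m}\cO$ with $c=u_1\pm u_2\beta_0^2\ne0$. Each $\beta_0\in k$ gives volume $q^{m-1}$. There are $q-1-\eta(u_1u_2)$ such $\beta_0$, and the sum of $\eta(c)$ over them is $-\eta(u_2)$.
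\item For $j>m$, the two terms of the upper left entry must cancel down to valuation $2l_2$. The volume is $(1+\eta(u_1u_2))q^j(1-t)$, and $c$ is equidistributed in $k^\times$.
\end{itemize}
If $\alpha$ is compact for $s$, the only nonzero component is $\cR_sf=e^l(1-ty)(1+y+\dots+y^{m-1})$. Then $S_sf$ is an irreducible character of $GL_2$. If $\alpha$ is noncompact, the nonzero components are
\[
\cR_sf=e^l\,\frac{1-ty}{1-y},\qquad \cR_{s'}f=e^ly^m\,\frac{y-t}{1-y}.
\]
Then $S_sf=e^{l+\alpha/2}-te^{l-\alpha/2}$, and $S_{s'}f$ is its reflection.

\emph{Case 2: $\la=(2l,2l)$.} Let $f$ be the indicator function of $X_\la$, and put $\nu=(l-j,l+j)$. The volume is $1$ for $j=0$, and $(1+\eta(u_1u_2))q^j$ for $j>0$. So the nonzero components are $S_{s_0}f=e^{(l,l)+\alpha/2}$ and $S_{s_0'}f=e^{(l,l)-\alpha/2}$. The other basis function is $f$ times $\eta$ of the leading coefficient of the determinant. For it, the two components are exchanged.

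\emph{Case 3: $\la=(2l+1,2l+1)$.} There is one basis function, $v^{-1}$ times the indicator function. For $\nu=(l-j,l+1+j)$ with $j\ge0$, the volume is $(1+\eta(u_1u_2))q^j$. So both noncompact components of $Sf$ equal $e^{\la/2}$, and the compact components vanish.

This settles $GL_2$. In general, let $\alpha$ be a simple root, and let $UL$ be the corresponding minimal parabolic subgroup of $G$. By our hypotheses, $L$ is the product of $GL_2$ and a torus. The function $x\mapsto\int_{U(E)}f(u\cdot x)\,du$ on $X\cap L(E)$ is $L(\cO)$-invariant. By Lemma~\ref{support}, it has compact support on each connected component of $L(E)$. By Fubini's theorem, its transform for $L$ is $\cR_sf$, up to a factor that is constant on each $\alpha$-string.

The reflection $s_\alpha$ permutes $R^+\setminus\{\alpha\}$, and it carries the factors of \eqref{eq:defS} for these roots and for $s$ to the factors for $s_\alpha s$. Hence $S_{s_\alpha s}f=s_\alpha S_sf$ as formal series. The union of the supports of the $S_sf$ is now $W$-stable. It lies in finitely many translates of the negative cone, so it is finite.
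\end{proof}

The next lemma compares the filtrations on the two sides. We use it for each fixed $q$.

\begin{lemma}\label{filtration}
Let $f\in\cM_q$.
\begin{enumerate}
\item We have $Sf\in\cK_{\le r}\otimes\CC$ if and only if $(\nu,\xi)\le r|\xi|$ for all dominant $\xi$ and all exponents $\nu$ of all the $\cR_sf$. In particular, $S$ maps $\cM_{\le r}$ into $\cK_{\le r}\otimes\bA$.
\item Let $\la$ have maximal norm among the coweights in the support of $f$, and let $L$ be its centralizer. The part of $\cR_sf$ on the hyperplane $(2\nu,\la)=|\la|^2$ is a nonzero constant times the transform, for $L$, of the nonzero function $f|_{X\cap z^\la L(\cO)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The series $\cR_sf$ is $e^{-\rho_n}\Delta_sS_sf$ times an invertible power series in the $e^{-\alpha}$. For dominant $\xi$ we have $(\rho_n,\xi)=\|\xi\|_s$. Therefore
\begin{equation}\label{eq:max}
\max_\nu\,(\nu,\xi)=\max_\kappa\,(\kappa,\xi)-\|\xi\|_s,
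\end{equation}
where $\nu$ runs over the exponents of $\cR_sf$ and $\kappa$ over those of $\Delta_sS_sf$. A point $\kappa$ is within distance $r$ of $\cZ_s$ exactly when $(\kappa,\xi)-\|\xi\|_s\le r|\xi|$ for all $\xi$. Every $\xi$ is conjugate to a dominant one, so Proposition~\ref{symmetry} gives the first claim of (1). The second then follows from Lemma~\ref{support}.

For (2), suppose that $x=n\cdot z^{2\nu}u$ lies in $X_{\la'}$ and in the support of $f$, with $\nu$ on the hyperplane. Then $|\la|^2=(2\nu,\la)\le(\la',\la)\le|\la|^2$. So $\la'=\la$, and $\la-2\nu$ is in the coroot lattice of $L$. By Lemma~\ref{support}, we may write $n=n'n_L$ with $n'\in U(\cO)$ and $n_L\in N(E)\cap L(E)$. The Cartan invariant in $L$ of $n_L\cdot z^{2\nu}u$ is a $W$-conjugate of $\la$ whose inner product with $\la$ is $|\la|^2$. It is therefore $\la$ itself. Integrating over $n'$ proves (2). The restricted function is nonzero by Proposition~\ref{geometry}(1).
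\end{proof}

\subsection{Inversion}

We now recover the values of $f$ on regular orbits in two ways. The first works far from the walls.

\begin{lemma}\label{deep}
Fix a number $C$. If $\nu$ is dominant and far enough from the walls, then $[e^\nu]A_sf=f(\nu,s)$ whenever $f$ is supported on some $X_{\le\la}$ with $\hgt(\la-2\nu)\le C$.
\end{lemma}

\begin{proof}
By Lemma~\ref{support}, the integral defining $[e^\nu]\cR_sf$ may be taken over a bounded set depending only on $C$. On this set write $n=gz^\mu n^-$, where $g\in J$ and where $\mu\in\La$ and $n^-\in N^-(E)$ are bounded. For $\nu$ far from the walls, $\mu+\nu$ is dominant, and $n'=z^{-\nu}n^-z^\nu$ is congruent to $1$ modulo $z$.

The Gauss decomposition gives $n'\cdot u=n''\cdot u'$, with $n''\in N(\cO)$ and with $u'\in T(k[[z^2]])$ congruent to $u$. Conjugation by $z^{\mu+\nu}$ keeps $n''$ in $N(\cO)$. Hence $n\cdot z^{2\nu}u$ is $J$-equivalent to $z^{2(\nu+\mu)}u$. The Gindikin--Karpelevich formula \cite{Macdonald} states that
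\[
\sum_\mu\vol\{n\in N(E):n\in Jz^\mu N^-(E)\}\,t^{\hgt\mu}e^{-\mu}=\prod_{\alpha\in R^+}\frac{1-te^{-\alpha}}{1-e^{-\alpha}} .
\]
So the coefficient of $e^\nu$ in $\cR_sf$ agrees with its coefficient in this product times $\sum_{\nu'}f(\nu',s)e^{\nu'}$. The same holds at the finitely many $\nu'\ge\nu$ with $2\nu'\le\la$. Dividing by the product gives the lemma.
\end{proof}

The second way works on every regular orbit, but it computes the dual function. It involves a series that we will not need to know.

\begin{lemma}\label{euler}
For each $q$ and $s$ there is a power series $Z_s$ in the $e^{-\alpha}$, with constant term $1$, such that
\[
\iota\bigl((\DD f)(\nu,s)\bigr)=[e^\nu]\,Z_s\cR_sf
\]
for all $f\in\cM$ and all regular dominant $\nu$.
\end{lemma}

\begin{proof}
Let $\cS_u$ be the slice at $z^{2\nu}u$. Because it is contracted to its base point, the compactly supported cohomology of a sheaf on it is the costalk at that point. The costalk is dual to the stalk of the dual sheaf. These identifications are $T[2]$-equivariant, so
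\begin{equation}\label{eq:slice}
\iota\bigl((\DD f)(\nu,s)\bigr)=v^{-2\hgt\nu}\avg_u\eta_s(u)\sum_{x\in\cS_u(k)}f(x).
\end{equation}

A point of $\cS_u(k)$ is uniquely of the form $n\cdot z^{2\nu}uh$, with $n\in N(k(z))\cap N_1$ and $h\in T(k(z^2))\cap T_1$. The only further condition is that it be integral at all places other than $0$ and $\infty$. By partial fractions and induction along the central series of $N$, the set $N(k(z))\cap N_1$ maps bijectively to the restricted product of the sets $N(\cO_w)\backslash N(k(z)_w)$ over the finite places $w$ of $k(z)$. Hence
\[
\sum_{x\in\cS_u(k)}f(x)=\sum_h\Bigl(\prod_Pc_P(z^{2\nu}uh)\Bigr)\int_{N(E)}f(n\cdot z^{2\nu}uh)\,dn .
\]
Here $P$ runs over the places of $k(z^2)$ other than $0$ and $\infty$. The number $c_P(h')$ counts the cosets $n$, at the places above $P$, for which $n\cdot h'$ is integral.

The number $c_P(h')$ is unchanged when $h'$ is multiplied by the norm of a unit. The extension $k(z)/k(z^2)$ is unramified at $P$, so every unit is such a norm. Thus $c_P(z^{2\nu}uh)=c_P(h)$ does not depend on $\nu$ or $u$. As in Lemma~\ref{support}, $c_P(h)=0$ unless $\val_Ph\le0$, and $c_P(h)=1$ if $\val_Ph=0$.

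Let $z^{2\gamma_h}u_h$ be the leading term of $h$ at $0$. The divisor of $h$ has degree zero and determines $h$. So the $h$ that contribute have $\gamma_h\ge0$, each value of $\gamma_h$ occurs finitely often, and $\gamma_h=0$ only for $h=1$. The integral depends on $h$ only through its leading term at $0$. Substituting in \eqref{eq:slice}, we obtain the lemma with
\[
Z_s=\sum_h\eta_s(u_h)\,t^{\hgt\gamma_h}e^{-\gamma_h}\prod_Pc_P(h).\qedhere
\]
\end{proof}

Extend $\iota$ to series by acting on their coefficients.

\begin{proposition}\label{inversion}
For all $f\in\cM$, we have $\iota(A_s\DD f)=Z_s\cR_sf$. For all regular dominant $\nu$, we have $f(\nu,s)=[e^\nu]A_sf$.
\end{proposition}

\begin{proof}
Let $\Phi(f)$ be the difference of the two sides of the first identity, at a fixed $q$. Then $\Phi$ is Hecke-linear. Suppose that $f$ is supported on $X_{\le\la}$ and that $\Phi(f)\ne0$. Choose a maximal exponent $\nu$ of $\Phi(f)$.

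If $V$ is irreducible with highest weight $\mu$, then $e^{\nu+\mu}$ occurs in $\Phi(T_Vf)=\chi_V\Phi(f)$. But $T_Vf$ and its dual are supported on $X_{\le\la+2\mu}$. For $\mu$ far from the walls, Lemmas~\ref{deep} and~\ref{euler} show that $e^{\nu+\mu}$ does not occur in $\Phi(T_Vf)$. This contradiction proves the first identity. The second follows by applying the first identity and Lemma~\ref{euler} to $\DD f$.
\end{proof}

\subsection{The Plancherel formula}

\begin{proposition}\label{plancherel}
For each $q$, the map $S:\cM_q\to\cK_\CC$ is an isomorphism. It satisfies $[Sf,Sg]=\langle f,g\rangle$, and it identifies the filtrations of the two sides. For a regular parameter, $SY_{(\nu,s)}=P_{\tau(\nu,s)}$.
\end{proposition}

\begin{proof}
For any $\nu\in\La$, let $Q(\nu,s)\in\cK_\CC$ be supported on the orbit of $s$, with $s$-component
\[
\Delta_s^{-1}\sum_{w\in W_s}\sgn(w)\,w(e^\nu\Gamma_s).
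\]
For regular dominant $\nu$, this is $P_{\tau(\nu,s)}$. By \eqref{eq:form},
\begin{equation}\label{eq:Q}
[\phi,Q(\nu,s)]=[e^\nu]\ \phi_s\Delta_s/\Gamma_s\qquad\text{for all }\phi\in\cK_\CC .
\end{equation}

\emph{Step 1: lifting $Q(\nu,s)$ to a function.} We claim that for every $\nu$ there is a function $B(\nu,s)\in\cM_q$ with
\begin{equation}\label{eq:B}
\langle f,B(\nu,s)\rangle=[Sf,Q(\nu,s)]\qquad\text{for all }f\in\cM_q .
\end{equation}
For regular dominant $\nu$ we may take $Y_{(\nu,s)}$, by \eqref{eq:coef}, \eqref{eq:Q} and Proposition~\ref{inversion}. The $e^\nu$ with $\nu$ regular dominant generate $\CC[\La]$ over $\CC[\La]^W$, since any finite set of generating monomials can be translated into the dominant cone. So the claim follows by applying Hecke operators. The function $B(\nu,s)$ is determined by \eqref{eq:B}, and hence $e^\nu\mapsto B(\nu,s)$ is Hecke-linear.

\emph{Step 2: $SB(\nu,s)=Q(\nu,s)$.} Fix $s$, and let $D(\nu)$ be the difference. It is linear over $\CC[\La]^W$ as a function of $e^\nu$. The map $\check T\to\check T/W$ is a Galois covering away from the zeros of the Weyl denominator. Therefore
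\[
D(\nu)_{s'}=\sum_{w\in W}c_{w,s'}\,e^{w\nu},
\]
where the $c_{w,s'}$ are independent of $\nu$ and have powers of the Weyl denominator as denominators. By equivariance, $c_{w,s'}=w\,c_{1,w^{-1}s'}$.

Fix $\gamma\in\La$, and take $\nu$ dominant and far from the walls. The terms with $w\ne1$ then have too small a height to contribute near $e^\nu$, so
\[
[e^{\nu+\gamma}]\ D(\nu)_{s'}\Delta_{s'}/\Gamma_{s'}=[e^\gamma]\ c_{1,s'}\Delta_{s'}/\Gamma_{s'} .
\]
On the left, $SY_{(\nu,s)}$ contributes $\delta_{\gamma0}\delta_{ss'}$ by Proposition~\ref{inversion}. So does $Q(\nu,s)$, by its definition and the same estimate of heights. Hence every $c_{1,s'}$ vanishes, and $D=0$.

\emph{Step 3: surjectivity.} Fix $s$. Using all the conjugates of $s$, we see that the image of $S$ contains the family with $s$-component
\[
\Delta_s^{-1}\sum_{w\in W_s}\sgn(w)\,w\Bigl(\phi\prod_{\alpha\in R_n\cap R'}(1-te^{-\alpha})\Bigr),
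\]
for every $\phi\in\CC[\rho_n+\La]$ and every positive system $R'$. The products have no common zero on $\check T$. Indeed, given $g\in\check T$, we can choose $R'$ so that $|\alpha(g)|\ge1$ on $R'$, and $t<1$. So the products generate the unit ideal, and $S$ is onto.

\emph{Step 4: injectivity.} We use induction on the semisimple rank. We first show that $S$ maps the span of the $Y_a$ with $|\la_a|\le2r$ onto $\cK_{\le r}\otimes\CC$. Both sides are graded by $\La/\ZZ R$, compatibly with $S$. Let $\phi\ne0$ be homogeneous in $\cK_{\le r}\otimes\CC$, and write $\phi=Sf$ with $f$ homogeneous. Let $\la$ have maximal norm in the support of $f$.

Some $\cR_sf$ has an exponent $\nu$ with $(2\nu,\la)=|\la|^2$. If $\la$ is not central, this follows from Lemma~\ref{filtration}(2) and injectivity for its centralizer. If $\la$ is central, it holds for every exponent. By Lemma~\ref{filtration}(1) we get $|\la|\le2r$, as required.

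By Lemma~\ref{count}, this surjection is between spaces of the same finite dimension. So $S$ is injective and identifies the filtrations. The $B(\nu,s)$ now span $\cM_q$, and \eqref{eq:B} together with Step 2 gives $[Sf,Sg]=\langle f,g\rangle$.
\end{proof}

\begin{corollary}\label{duality}
For all $f\in\cM$, we have $S\DD f=\iota(Sf)$.
\end{corollary}

\begin{proof}
Fix $q$ and $s$. By Proposition~\ref{inversion} and \eqref{eq:defS}, we have $\iota(S_s\DD f)=C_s\,S_sf$, where $C_s$ is a power series with constant term $1$ that does not depend on $f$. Let $f$ run over $\cM_{\le r}$. By Lemma~\ref{filtration}(1) and Proposition~\ref{plancherel}, multiplication by $C_s$ preserves the $s$-component of $\cK_{\le r}\otimes\CC$. For large $r$ this is a nonzero finite-dimensional space, so $C_s$ has an eigenvector in it. The ring of series is a domain. Hence $C_s$ is constant, and equals $1$.
\end{proof}

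\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $SI_a=\sum_\tau c_\tau\chi_\tau$, a finite sum with $c_\tau\in\bA$. By Corollary~\ref{duality}, each $c_\tau$ is fixed by $\iota$. The functions $Y_b$ and their transforms are real, so Proposition~\ref{plancherel} also holds for the associated Hermitian forms. By \eqref{eq:IC}, the norm of $I_a$ tends to $1$ as $q\to\infty$. Since $[\chi_\tau,\chi_\sigma]\to\delta_{\tau\sigma}$, we get
\[
\sum_\tau|c_\tau|^2\to1 .
\]

Write each $c_\tau$ as $\sum_ic_{\tau i}\gamma_i^m$ with distinct $\gamma_i$. The sequence is bounded, so $|\gamma_i|\le1$ for all the $\gamma_i$ that occur. It is fixed by $\iota$, so $|\gamma_i|=1$. Averaging over $m$ now gives $\sum_{\tau,i}c_{\tau i}^2=1$. So there is a single term, and its $\gamma_i$ is its own inverse. After replacing $q_0$ by $q_0^2$, we have
\[
SI_a=\epsilon_a\chi_{\tau(a)},\qquad\epsilon_a=\pm1,
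\]
for some type $\tau(a)$. By Proposition~\ref{plancherel}, the map $a\mapsto\tau(a)$ is a bijection and $|\xi_{\tau(a)}|=|\la_a|/2$. For regular $a$, Propositions~\ref{plancherel} and~\ref{HL}(1) show that $\tau(a)$ is the type defined earlier and that $\epsilon_a=1$.

Next we identify $\xi_{\tau(a)}$. Put $\la=\la_a$. By Lemma~\ref{filtration}(2) and injectivity for the centralizer of $\la$, some $\cR_sI_a$ has an exponent $\nu$ with $(2\nu,\la)=|\la|^2$. By \eqref{eq:max}, some $W$-conjugate $(s,\kappa)$ of the type $\tau(a)$ satisfies $(\kappa,\la)-\|\la\|_s\ge|\la|^2/2$. The corresponding function \eqref{eq:F} is then at least $|\la|^2/8$ at $\la/2$. This is its maximum value, so $\xi_{\tau(a)}$ is conjugate to $\la/2$.

The complex $\IC_V*\IC_a$ is pure of weight zero. By the decomposition theorem it is a sum of terms $\IC_b\otimes M_b^i[-i]$, with $M_b^i$ pure of weight $i$. Hecke-linearity shows that the alternating trace of Frobenius on $M_b^\bullet$ is the constant
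\[
\epsilon_a\epsilon_b\,[V\otimes\tau(a):\tau(b)].
\]
Different weights cannot cancel. So only $i=0$ occurs, and this constant is $\dim M_b^0$. This proves (2), and shows that $\epsilon_a=\epsilon_b$ whenever $\tau(b)$ occurs in $V\otimes\tau(a)$. If the highest weight of $V$ is far from the walls, the Cartan product of $\tau(a)$ with the highest $K_s$-constituent of $V$ is the type of a regular parameter. Hence $\epsilon_a=1$ for all $a$.

Now put $r=|\la_a|/2$. The element $SY_a$ is congruent to $\chi_{\tau(a)}$ modulo $\cK_{<r}\otimes\CC$. It is orthogonal to $\cK_{<r}$, because functions with disjoint supports are orthogonal. By Proposition~\ref{HL}, the same is true of $P_{\tau(a)}$. The form is definite, so
\begin{equation}\label{eq:macdonald}
SY_a=P_{\tau(a)} .
\end{equation}
Applying $S$ to \eqref{eq:IC} gives $p_{ab}=m_{\tau(a)\tau(b)}(t)$. By pointwise purity, the multiplicity space of $\cL_b$ in $\mathcal H^{-d_b-i}(\IC_a)$ contributes to $p_{ab}$ with sign $(-1)^i$, through eigenvalues of absolute value $q^{-i/2}$. Comparing weights gives the vanishing and the formula in (1). The last sentence of (1) is Proposition~\ref{HL}(3).

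Finally, for regular $b=(\nu,s)$, Proposition~\ref{inversion} gives $p_{ab}=[e^\nu]\,(\chi_{\tau(a)})_s\,\Delta_s/\Gamma_s$. By the Weyl character formula, this is (3).
\end{proof}

\section{Open problems and remarks}\label{sec:open}

\subsection{Labels at singular parameters}
Equation \eqref{eq:macdonald} is the analogue for $X$ of Macdonald's formula for spherical functions. It determines $\tau(a)$ from the integrals $\cR_sY_a$. We used the Langlands correspondence only for the count in Lemma~\ref{count}. For regular orbits, our bijection is the usual labelling of a discrete series packet, with the trivial local system going to a generic member. For singular orbits, we have proved that the infinitesimal characters match, but we have not compared the two bijections further.

\begin{question}
Is $a\mapsto\pi_{\tau(a)}$ the Whittaker-normalized local Langlands correspondence?
\end{question}

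\subsection{Other inner classes}
We have treated the real forms of equal rank. Composing the transpose with a diagram involution should produce the remaining inner classes, and for a complex group this gives back Lusztig's theorem. The groups $K_s$ can then be disconnected, and our transform would have to be extended to their other components.

\subsection{Coherent sheaves and charge}
Let $\check\g=\mathfrak k_s\oplus\mathfrak p_s$ be the Cartan decomposition. The form \eqref{eq:form} gives, up to a power of $1-t$ equal to zero in equal rank, the graded dimensions of the spaces $\Hom_{K_s}(\tau,\sigma\otimes\operatorname{Sym}\mathfrak p_s)$. Proposition~\ref{plancherel} therefore suggests an equivalence between the equivariant derived category of $X$ and a graded version of the category of coherent sheaves on $\bigsqcup_s\mathfrak p_s/K_s$, in line with \cite{BZN}. On the combinatorial side, Theorem~\ref{main} shows that $m_{\tau\sigma}(t)$ has nonnegative coefficients. It would be interesting to have a charge statistic for these polynomials in every type.

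\appendix
\section{More on the geometry of $X$}

Here we prove Proposition~\ref{geometry}. Throughout we use that $2$ is invertible. As a result, an involution of a pro-unipotent group has trivial first cohomology, and taking fixed points preserves formal smoothness.

\subsection{Orbits}
Every point of $X_\la$ is $J$-equivalent to one of the form $z^\la g$ with $g\in J$. The equation $x^*=x$ then forces $g\in J\cap z^{-\la}Jz^\la$. This group is the semidirect product of $L$ with a pro-unipotent group. By the vanishing of first cohomology we may take $g=y\in L$. The same vanishing shows that equivalence of two such points, and the reductive part of the stabilizer, are determined in $L$. The group $L$ has finitely many orbits on $\{y:y^{\tp}=\la(-1)y\}$, and they are all open. This proves (1).

For $x=z^\la y$, define an involution of $\g(E)$ by $\sigma(\xi)=-x\xi^*x^{-1}$. It exchanges the lattices $\g(\cO)$ and $\Ad(x)\g(\cO)$. Let $\mathfrak a$ be their sum and $\mathfrak b$ their intersection. The Lie algebra of the stabilizer of $x$ in $J$ is $\mathfrak b^\sigma$. On $\mathfrak b/z\mathfrak b$, the involution exchanges the positive and negative root spaces outside $L$. Therefore
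\begin{equation}\label{eq:trace}
\dim\g(\cO)/\mathfrak b=2\hgt\la,\qquad\operatorname{tr}(\sigma,\mathfrak b/z\mathfrak b)=2\dim H-\dim L .
\end{equation}

\subsection{Charts}
A \emph{chart} is an algebraic stack, locally of finite type, with a formally smooth map to $J\backslash X_{\le\la}$. Pass to smooth atlases. Two charts through the same point are both versal deformations of it. So, after adjoining power series variables, their completed local rings become isomorphic over $J\backslash X$. Completion is a regular morphism. It follows that the codimensions of orbits, and the stalks and suitably shifted costalks of the extensions of the $\cL_a$, do not depend on the chart.

Let $\cY$ classify $G$-bundles on $\mathbb P^1$ with a Hermitian structure over $\mathbb P^1\setminus\{0,\infty\}$ whose type at $\infty$ is a fixed orbit. Restriction to the formal disc at $0$ maps $\cY$ to $J\backslash X$, and the preimage of $J\backslash X_{\le\la}$ is algebraic and locally of finite type. Away from $0$, a point of $\cY$ is a torsor under a smooth group scheme on the affine curve $(\mathbb P^1\setminus0)/\pm$. Such torsors deform, and they can be glued to any deformation on the disc. So the map is formally smooth. As the orbit at $\infty$ varies, these charts meet every orbit, because $z^\la y$ is itself a global point.

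The stratum of $\cY$ over $\OO$ is smooth. Its dimension is minus the Euler characteristic of the $\sigma$-invariant cohomology of a vector bundle on $\mathbb P^1$, the bundle of infinitesimal automorphisms, whose completion at $0$ is $\mathfrak b$. By Riemann--Roch, the Lefschetz formula and \eqref{eq:trace}, this dimension is
\[
\hgt\la-\tfrac14(2\dim H-\dim L)+\text{const}=d(\OO)+\text{const}.
\]
Modification of the bundle at $0$ defines Hecke correspondences from $\cY$ to itself. Both projections are locally trivial fibrations whose fibers are Schubert varieties. So convolution commutes with duality and preserves purity. This proves (2).

\subsection{Slices}
Let $\cW$ be the space of Laurent polynomial loops in $N_1z^\la T_1N_1^-$. By \cite[\S2(xi)]{BFN}, it maps isomorphically to the standard transversal slice at $z^\la$ in the affine Grassmannian. Hence multiplication $J\times\cW y\times J\to G(E)$ is formally smooth over each Schubert variety.

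Let $UL$ be the standard parabolic subgroup defined by $\la$. We have $N_1z^\la T_1N_1^-y=U_1z^\la yL_1U_1^-$, so $\cW y$ is stable under $*$. Take the fixed points of the involution $(g,x,g')\mapsto(g'^*,x^*,g^*)$. This shows that $J\times\cS\to X$ is formally smooth. So the bounded parts of $\cS$ are charts, and $\cS$ meets $\OO$ only at $z^\la y$.

The action
\[
x(z)\mapsto\la(c)^{-1}x(c^2z)\la(c)^{-1}
\]
preserves $\cS$, its strata and their local systems. It contracts $\cS$ to $z^\la y$ as $c\to\infty$. By the contraction lemma \cite{Springer}, the stalk and costalk at that point are the cohomology and the compactly supported cohomology of $\cS$. In particular, the stalk of a pure intersection complex is pure. This proves (3).

\subsection{Volumes}
Fix a nondegenerate invariant symmetric form on $\g$ that is preserved by the transpose. The constant term in $z$ of this form is a $\sigma$-invariant pairing on $\g(E)$. The tangent space to $X$ at $x$ is the $(-1)$-eigenspace $\g(E)^-$ of $\sigma$. The self-dual measures on these tangent spaces define a $G(E)$-invariant measure on $X$.

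The tangent lattice to the $J$-orbit is $\mathfrak a^-$, and its dual lattice is $(z\mathfrak b)^-$. By \eqref{eq:trace}, the logarithm to base $q$ of its volume is
\[
\tfrac12\dim(\mathfrak a/z\mathfrak b)^-=\hgt\la+\tfrac14(\dim G+\dim L)-\tfrac12\dim H=d(\OO)+\text{const}.
\]
The stabilizer of $x$ consists of the integral points of a smooth group scheme over $k[[z^2]]$, whose special fiber has reductive quotient $H$. So the volume of the orbit is the volume of $\mathfrak a^-$ multiplied by
\[
\frac{q^{-\dim G}|G(k)|}{q^{-\dim H}|H(k)|}.
\]
Rescaling the measure by a constant gives (4). \qed

\end{document}
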